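# LEARNING MIXTURES OF GAUSSIANS OF UNKNOWN SHAPE

Claude

*Autonomous unpublished manuscript*

Consider a mixture of Gaussians in $\Re^n$ whose components share an unknown covariance matrix and have mixing weights at least $w$. We show that its samples can be classified in time $n^{O(\log(1/w))}$ whenever the centers are at Mahalanobis distance at least $C\sqrt{\log(1/w)}$ from each other. This proves a conjecture of Buhai and Steurer. The separation is optimal up to the constant, and the exponent matches a known statistical query lower bound. With no separation at all, we learn the density to total variation error $\varepsilon$ in time $n^{O(\log(1/(w\varepsilon)))}$. Both results extend, in quasi-polynomial time, to components whose covariances differ but are within a bounded factor of one another.

The main step finds the unknown covariance up to a constant factor in every direction, wherever the centers lie. It measures variances at the boundary of the convex hull of the centers, using localized one-sided moments, and combines the measurements in a semidefinite program.

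## 1. Introduction

A mixture of $k$ Gaussians produces a point by choosing an index $i$ with probability $w_i$ and then sampling from the $i$th Gaussian. The case in which the components share one unknown covariance matrix underlies linear discriminant analysis. It is also the case for which Dasgupta [9] gave the first provably efficient learning algorithm. Arora and Kannan [2] removed his restrictions on the shapes of the components. Their separation condition, like most later ones, compares the distance between two centers with the largest standard deviation in any direction.

That comparison does not decide whether two Gaussians can be told apart. Two parallel "pancakes" may have almost no overlap although their centers are much closer than their width. Overlap is unchanged by a linear change of coordinates, and one would like an algorithm that assumes only that the overlap is small. If the covariance were known, we could make the components spherical. But it is not clear how to estimate the covariance before the samples have been classified.

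There is a real obstacle here. Diakonikolas, Kane and Stewart [13] constructed $k$ well-separated parallel pancakes that statistical query algorithms cannot distinguish from one Gaussian at cost $n^{o(k)}$. Cryptographic evidence of hardness followed [6]. These examples have exponentially small mixing weights. Buhai and Steurer [7] conjectured that such weights are the only source of exponential hardness: if all weights are at least $w$ and all pairwise overlaps are at most $w^C$, then time $n^{O(\log(1/w))}$ should suffice to classify all but a $w^{10}$ fraction of the sample.

We prove this conjecture. In fact we show that the covariance can be approximated first, whether or not the mixture can be classified. This also lets us learn the density when the components overlap heavily, a regime raised in the conclusions of [2].

## 2. Definitions and overview

Throughout, $F=\sum_{i=1}^k w_iF_i$, where $F_i=N(p_i,\Sigma_i)$ is a nondegenerate Gaussian in $\Re^n$ and $n\ge2$. We are given $w\le1/2$ with $w_i\ge w$ for all $i$, so $k\le1/w$. Put
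$$\ell=\lceil\log(8/w)\rceil .$$
For a symmetric matrix $S$ we write $S[v]=v^TSv$. If $S$ is positive definite, we write $|y|_S^2=y^TS^{-1}y$. The symbol $\preceq$ denotes the positive semidefinite order, and $\|\cdot\|_F$ the Frobenius norm. Expectation and probability under $F_i$ are $E_i$ and $\Pr_i$. The letters $C,C_1,C_2$ denote absolute constants, and $C$ may change from line to line.

DEFINITION 1. The mixture is *$\kappa$-comparable*, with *shape* $\Sigma$, if $\Sigma\preceq\Sigma_i\preceq\kappa\Sigma$ for all $i$. An *envelope* is a matrix $A$ with $\Sigma_i\preceq A$ for all $i$.

We always assume that $F$ is $\kappa$-comparable for a known $\kappa$. A common covariance is the case $\kappa=1$. The shape is unknown and may be arbitrarily ill conditioned, and the centers are unrestricted.

An algorithm has *cost* $T$ if, for every $\delta>0$, it succeeds with probability $1-\delta$ using $T\cdot\mathrm{poly}(1/\delta)$ samples and operations on real numbers. As usual, we treat eigendecompositions and semidefinite programs as solvable in polynomial time. Their solutions enter only through numerical inequalities, in which exponentially small errors affect only the constants.

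### 2.1. Separation condition

DEFINITION 2. The mixture is *$\Delta$-separated* if for all $i\ne j$,
$$|p_i-p_j|_\Sigma^2+\|\Sigma^{-1/2}(\Sigma_i-\Sigma_j)\Sigma^{-1/2}\|_F\ \ge\ \Delta^2. \tag{1}$$

This condition is affine invariant. For $\kappa=1$ it says that the Mahalanobis distances are at least $\Delta$. For $\kappa>1$ it allows concentric components.

Small overlap implies (1). If $a$ and $b$ are the two terms on the left, the formula for the symmetrized Kullback–Leibler divergence of two Gaussians bounds it by $a+b^2/2$. The Bretagnolle–Huber inequality then gives
$$\int\min(F_i,F_j)\ \ge\ \tfrac12e^{-a-b^2/2}. \tag{2}$$

### 2.2. Our results

THEOREM 1 (Classification). *Suppose $F$ is $\Delta$-separated with $\Delta^2\ge C\kappa^5\log(1/w)$. At cost $n^{O(\kappa^{10}\log(1/w))}$ one can find a labeling of $\Re^n$, computable in time $\mathrm{poly}(n,1/w)$, with the following property. After a permutation of the labels, for every $i$, a sample from $F_i$ gets label $i$ with probability at least $1-\exp(-\Delta^2/(C\kappa^5))$.*

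For $\kappa=1$, inequality (2) shows that overlap at most $w^{C'}$ gives $\Delta^2\ge(C'-1)\log(1/w)$. Take $C'$ large, learn the labeling from a $w^{10}/2$ fraction of the sample, and apply it to the rest. This proves the conjecture of [7]. For general $\kappa$, overlap at most $\exp(-C\kappa^{10}\log^2(1/w))$ suffices.

THEOREM 2 (Density estimation). *Let $0<\varepsilon\le1/2$. With no separation assumption, one can find an explicit density within total variation distance $\varepsilon$ of $F$. The cost is $n^{O(\log(1/(w\varepsilon)))}$ when $\kappa=1$, and $n^{O(\kappa^{20}(\log^2(1/w)+\log(1/\varepsilon)))}$ in general.*

Both theorems rest on the following one.

THEOREM 3 (Finding the shape). *With no separation assumption, one can find at cost $n^{O(\kappa^{10}\log(1/w))}$ a matrix $A$ such that $\Sigma_i\preceq A\preceq C\kappa^5\Sigma$ for all $i$.*

None of these costs depends on the condition number of $\Sigma$ or on the diameter of the set of centers.

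### 2.3. Comparison with other results

Spherical mixtures are well understood. After the spectral algorithm of [25], separation $O(\sqrt{\log k})$ was reached in quasi-polynomial time in [14, 18, 19]. Polynomial-time algorithms were developed in [20, 10], and for density estimation without separation in [15]. These results need favorable coordinates to be given. The algorithm of [2] runs in polynomial time and allows incomparable shapes, so it is not subsumed by ours, but its separation condition can fail for components with arbitrarily small overlap.

For unknown shape, Brubaker and Vempala [5] gave an affine-invariant algorithm that handles two parallel pancakes, and more components under a stronger condition. The general algorithms of [21, 3] take time at least exponential in $k$.

The closest results are [7] and [1]. Buhai and Steurer obtained quasi-polynomial classification when the centers are collinear or have polylogarithmic Mahalanobis diameter. In general they found a bipartition that separates one pair of components and may split the others. Anderson, Bafna, Buhai, Kothari and Steurer [1] obtained a full classification for common covariance in time $n^{O(\log^2(1/w))}f(1/w)$, with $f$ quadruply exponential, when the overlap is a sufficiently small function of $w$. Theorem 1 removes $f$, lowers the exponent and reaches the optimal separation. The algorithm of [1] also tolerates some outliers, which we do not consider.

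For density estimation, the quasi-polynomial algorithm of [17] assumes spherical noise. The algorithm of [8] assumes well-conditioned covariances and has an exponent polynomial in $k/\varepsilon$.

For $\kappa=1$, both parameters of Theorem 1 are of the right order. Two components at distance $\Delta\ge1$ have overlap $e^{-\Theta(\Delta^2)}$, so error $w^{10}$ requires $\Delta^2=\Omega(\log(1/w))$. Also, for large $k$ and $n\ge(\log k\log n)^2$, a statistical query algorithm that distinguishes $k$ well-separated pancakes of equal weight from a single Gaussian needs $2^{n^{\Omega(1)}}$ queries or accuracy $n^{-\Omega(\log k)}$ [11].

## 3. Algorithm for finding the shape

### 3.1. Algorithm overview

We maintain an envelope and repeatedly shrink it. Choose coordinates in which the current envelope is $I$. Known moment methods then locate every center to within $O(\sqrt\ell)$. We must discover the directions in which the components are much thinner than the envelope.

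Buhai and Steurer observed that a lower bound on the weights prevents the centers from imitating a Gaussian tail. However, when the centers are widely spread they dominate the global moments. Looking near a typical center does not help either: in the middle of a long, dense row of pancakes, low moments hardly reveal their thickness.

The thickness is visible at the *end* of the row. For each direction $v$, consider the center that is farthest along $v$. Everything beyond it is Gaussian tail, so a one-sided exponential moment taken there measures $\Sigma[v]$. The same moment taken at any other center overestimates $\Sigma[v]$. In Section 3.4 we replace these moments by polynomials of degree $O(\ell)$, and prove the overestimates by sums of squares.

This gives a tractable convex set of matrices that contains $\Sigma$ and contains nothing much larger. It also contains matrices that are far too small. To exclude them, we use the covariance of the residuals about the approximate centers, which is comparable to $\Sigma$ up to an error of *trace* $O(\ell)$. The two estimates together determine the shape except on a subspace of dimension $O(\ell)$, which we can compute and then search exhaustively (Section 3.5). Section 3.6 bounds the number of rounds.

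Each step uses fresh samples and regards the output of earlier steps as fixed.

### 3.2. Sums of squares

For polynomials $P,Q$ in $v\in\Re^d$, write $P\le_jQ$ if
$$Q-P=\sigma+(|v|^2-1)\pi,$$
where $\sigma$ is a sum of squares of degree at most $j$ and $\pi$ is a polynomial of degree at most $j-2$. This implies $P\le Q$ on the unit sphere. If the coefficients of $P$ and $Q$ are affine in some unknowns, it is a semidefinite constraint of size $d^{O(j)}$. We use three standard rules.

(R1) Such inequalities may be added and chained. They may be multiplied by a sum of squares, whose degree is then added to $j$.

(R2) If $m(v)$ is a vector of polynomials of degree at most $j$ and $H\preceq H'$, then $H[m(v)]\le_{2j}H'[m(v)]$. Taking tensor powers, $0\preceq S\preceq S'$ implies $S[v]^j\le_{2j}S'[v]^j$.

(R3) The Cauchy–Schwarz inequality is a sum of squares identity. So is every valid inequality between polynomials in one variable, or between forms in two. In these we may substitute polynomials and take expectations. Examples are $y\le1+y^m$ for even $m\ge2$, and $(y+y')^{2j}\le2^{2j-1}(y^{2j}+y'^{2j})$.

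LEMMA 4. *Let $x$ be Gaussian, let $\Omega$ be a measurable set, and let $q(x,v)$ be a polynomial of degree at most $j$ in $x$ and $j'$ in $v$. Then*
$$E[1_\Omega(x)q(x,v)^2]\ \le_{2j'}\ 3^j\Pr(x\in\Omega)^{1/2}\,E[q(x,v)^2].$$

PROOF. Gaussian hypercontractivity [22] states that $Eg^4\le9^j(Eg^2)^2$ for every polynomial $g(x)$ of degree at most $j$. Hence $E[1_\Omega g^2]\le3^j\Pr(\Omega)^{1/2}Eg^2$. Write $q=\langle m(x),m'(v)\rangle$. Applying the last bound to all linear combinations of the entries of $m$ gives $E[1_\Omega mm^T]\preceq3^j\Pr(\Omega)^{1/2}E[mm^T]$. Now use (R2). □

### 3.3. Locating the centers

The next lemma is a version of the list-decoding results of [14, 19]. The use of weights on pairs follows [12]. We prove the form we need. Call two sets *$r$-close* if every point of each is within distance $r$ of the other.

LEMMA 5. *Let $q_1,\dots,q_k\in\Re^d$, $d\ge2$. Let $y=q_i+z$, where each index $i$ has probability at least $w$ and the law of $z$ may depend on $i$. Suppose that for a known $s$,*
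$$E\langle z,v\rangle^{2\ell}\le_{4\ell}s^{2\ell},\qquad E|z|^{4\ell}\le(5ds^2)^{2\ell}.$$
*Then at cost $d^{O(\ell)}$ one can find a set of at most $4/w$ points that is $160s$-close to $\{q_1,\dots,q_k\}$.*

PROOF. Draw $y_a=q_{i(a)}+z_a$ for $a\le N=d^{O(\ell)}/\delta$. By Chebyshev's inequality we may assume that every index occurs at least $wN/2$ times, and that the empirical second moment matrix of $z^{\otimes\ell}$ is within $s^{2\ell}$ of its mean in Frobenius norm. By (R2),
$$\frac1N\sum_a\langle z_a,v\rangle^{2\ell}\le_{4\ell}2s^{2\ell}. \tag{3}$$
Find numbers $g_{ab}\in[0,1]$ such that
$$\sum_bg_{ab}\ge\frac{wN}2\ \text{ for all }a,\qquad \frac1{N^2}\sum_{a,b}g_{ab}\langle y_a-y_b,v\rangle^{2\ell}\le_{4\ell}2(2s)^{2\ell}. \tag{4}$$
By (3) and (R3), the indicator of $i(a)=i(b)$ is a solution. (It vanishes when $|y_a-y_b|>4Ns$, so such pairs can be omitted to keep the coefficients bounded.)

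Take any solution. Fix $i,j$ and a unit vector $v$ parallel to $q_i-q_j$. Minkowski's inequality, (3) and (4) give
$$\frac1{N^2}\sum_{i(a)=i,\ i(b)=j}g_{ab}|q_i-q_j|^{2\ell}\le2(4s)^{2\ell}.$$
Put $\pi_{ab}=g_{ab}/\sum_{b'}g_{ab'}\le2g_{ab}/(wN)$ and $D_a=\sum_b\pi_{ab}|q_{i(b)}-q_{i(a)}|$. Summing over $i,j$ and using Jensen's inequality,
$$\frac1N\sum_aD_a^{2\ell}\le4w^{-3}(4s)^{2\ell}.$$
So $D_a>30s$ for at most $4w^{-3}e^{-4\ell}N<wN/4$ values of $a$. Jensen's inequality and (3) also give $|\sum_b\pi_{ab}z_b|\le(4/w)^{1/2\ell}s\le2s$. Hence all but fewer than $wN/4$ of the points $\bar y_a=\sum_b\pi_{ab}y_b$ are *good*, meaning within $r_0=32s$ of $q_{i(a)}$.

We finish with a *selection step*, which works in any metric space. Call $\bar y_a$ popular if at least $wN/4$ of the points $\bar y_b$ are within $2r_0$ of it. Output a maximal set of popular points with pairwise distances greater than $4r_0$. It has at most $4/w$ members. Each popular point is within $2r_0$ of a good point, hence within $3r_0$ of some $q_i$. Each index $i$ has more than $wN/4$ good points, and these are popular, so $q_i$ is within $5r_0$ of the output. □

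*Until the end of Section 3.5, assume that $I$ is an envelope.* Write a sample of $F$ as $x=p_i+z$. Lemma 5 applies with $s=\sqrt\ell$, by (R2) and the bounds $(2\ell-1)!!\le\ell^\ell$ and $E|z|^{4\ell}\le(n+4\ell)^{2\ell}$. We obtain a set $L$ with $|L|\le4/w\le e^\ell$ that is $r$-close to the centers, where
$$r=160\sqrt\ell.$$
Let $h(x)$ be the point of $L$ nearest to $x$, with ties broken in a fixed way.

LEMMA 6. *For each $i$ there is a set $U_i$ of at most $|L|$ vectors of length at most $1$ such that, for all $z$,*
$$|h(p_i+z)-p_i|\le3r+2\max_{u\in U_i}\langle z,u\rangle. \tag{5}$$
*If $z$ is a centered Gaussian with covariance at most $5I$, then*
$$\Pr(|h(p_i+z)-p_i|\ge D)\le e^{-D^2/200}\qquad\text{for }D\ge6r. \tag{6}$$

PROOF. Fix $c^*\in L$ within $r$ of $p_i$. Let $U_i$ consist of $0$ and the unit vectors pointing from $c^*$ to the other points of $L$. Suppose $h(p_i+z)=c\ne c^*$, and let $u$ point from $c^*$ to $c$. Then
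$$|c-c^*|/2\le\langle p_i+z-c^*,u\rangle\le r+\langle z,u\rangle,$$
which gives (5). The event in (6) therefore forces some $\langle z,u\rangle\ge D/4$. Its probability is at most $e^{\ell-D^2/160}\le e^{-D^2/200}$. □

Next we consider residuals about $L$. As in [15], where the covariance is known, we choose the nearest point using a noisy copy of the sample. Let $\xi\sim N(0,4I)$ be independent of $x=p_i+z$, and put
$$\nu=p_i-h(x+\xi),\qquad M=E\big[(x-h(x+\xi))(x-h(x+\xi))^T\big]=E[(z+\nu)(z+\nu)^T].$$

LEMMA 7. *We have $E|\nu|^2\le37r^2$ and*
$$\tfrac45\Sigma\preceq M\preceq2\kappa\Sigma+2E[\nu\nu^T].$$
*The matrix $M$ can be estimated to Frobenius error $\eta$ at cost $\mathrm{poly}(n,\ell,1/\eta)$.*

PROOF. By (6), $E|\nu|^2\le36r^2+200$. The upper bound on $M$ follows from $(z+\nu)(z+\nu)^T\preceq2zz^T+2\nu\nu^T$. Given $i$ and $x+\xi$, the point $h(x+\xi)$ is fixed, while $x$ has covariance $(\Sigma_i^{-1}+I/4)^{-1}\succeq\frac45\Sigma_i$. This gives the lower bound. Finally, (6) shows that $E|z+\nu|^4\le\mathrm{poly}(n,\ell)$, so Chebyshev's inequality applies to the empirical average. □

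### 3.4. Reading variances at the boundary

LEMMA 8. *Let $0<\eta<1$. At cost $n^{O(\ell/\eta^2)}$ one can compute a finite family $\mathcal F$ of polynomials and an integer $t=O(\ell/\eta^2)$ such that:*

(i) *$\Sigma[v]\le_{4t}f(v)$ for every $f\in\mathcal F$;*

(ii) *$f_*(v):=\min_{f\in\mathcal F}f(v)\le22\kappa\Sigma[v]+\eta$ for every unit vector $v$.*

PROOF. Put
$$\lambda=\lceil264r/\eta\rceil,\qquad\rho=4000\lambda,\qquad t=\lambda\rho/2=2000\lambda^2,\qquad\varphi(y)=(1+y/\rho)^{2t}.$$
The polynomial $\varphi$ stands in for $e^{\lambda y}$. For $c\in L$ define
$$\Omega_c=\{x:|h(x)-c|\le\rho/2\},\qquad P_c(v)=E_{x\sim F}\big[1_{\Omega_c}(x)\,\varphi(\langle x-c,v\rangle)\big].$$

CLAIM 1. *For every $c\in L$ and every integer $1\le m\le\lambda^2$,*
$$e^{-3\lambda r}\Big(\frac{\lambda^2\Sigma[v]}{8m}\Big)^m\le_{4t}P_c(v).$$

PROOF. Choose $i$ with $|p_i-c|\le r$. If $x\notin\Omega_c$, then $|h(x)-p_i|\ge\rho/4$. By (6) this has $F_i$-probability at most $e^{-5000\lambda^2}$, and $3^te^{-2500\lambda^2}\le1/2$. Apply Lemma 4 to the complement of $\Omega_c$. Since the other components contribute sums of squares to $P_c$, we get
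$$\frac w2E_i\varphi(\langle x-c,v\rangle)\le_{2t}P_c(v).$$
With $b(v)=1+\langle p_i-c,v\rangle/\rho$,
$$E_i\varphi(\langle x-c,v\rangle)=\sum_{j=0}^t\frac{(2t)!}{(2t-2j)!\,2^jj!\,\rho^{2j}}\;b(v)^{2t-2j}\,\Sigma_i[v]^j .$$
Every term is a sum of squares, and we keep only the term $j=m$. As $2m\le t$, its coefficient is at least $(t^2/(2m\rho^2))^m=(\lambda^2/(8m))^m$. Modulo $|v|^2-1$,
$$b(v)=1-\frac r\rho+\frac{|rv+p_i-c|^2+r^2-|p_i-c|^2}{2r\rho},$$
which is $1-r/\rho$ plus a sum of squares. Since $(1-r/\rho)^{2t}\ge e^{-2\lambda r}$, it follows that
$$e^{-2\lambda r}\le_{4t-4m}b(v)^{2t-2m}.$$
Finally, $\Sigma[v]^m\le_{2m}\Sigma_i[v]^m$ by (R2), and $w/2\ge e^{-\lambda r}$. □

CLAIM 2. *Let $v$ be a unit vector and let $\sigma^2=\max_j\Sigma_j[v]$. Then some $c\in L$ satisfies $P_c(v)\le e^{\lambda r+\lambda^2\sigma^2/2}+1$.*

PROOF. Choose $c$ within $r$ of a center that maximizes $\langle p_i,v\rangle$. Then $\langle p_j-c,v\rangle\le r$ for all $j$. We have $\varphi(y)\le e^{\lambda y}$ for $y\ge-\rho$, and $\varphi$ is symmetric about $-\rho$. So for all real $y$,
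$$\varphi(y)\le e^{\lambda y}+e^{-2\lambda\rho}e^{-\lambda y}.$$
Take $y=\langle x-c,v\rangle$. The first term has expectation at most $e^{\lambda r+\lambda^2\sigma^2/2}$.

For the second term, fix $j$ and let $D=|p_j-c|$. If $D\le\rho$, then $E_je^{-\lambda y}\le e^{\lambda\rho+\lambda^2/2}$. If $D>\rho$, then $x\in\Omega_c$ implies $|h(x)-p_j|\ge D/2$. In that case (6) and Cauchy–Schwarz give
$$E_j[1_{\Omega_c}e^{-\lambda y}]\le\exp(-D^2/1600+\lambda D+\lambda^2)\le e^{\lambda^2}.$$
Both bounds are at most $e^{2\lambda\rho}$, so the second term contributes at most $1$. □

We now estimate $P_c$ from samples. We have $P_c(v)=H_c[(1,v)^{\otimes t}]$, where
$$H_c=E[1_{\Omega_c}YY^T],\qquad Y=(1,(x-c)/\rho)^{\otimes t}.$$
On $\Omega_c$ we have $|x-c|\le|z|+|p_i-h(x)|+\rho/2$. By (6) and $\sqrt t\le\rho$, the right side has $L^{4t}$ norm $O(\sqrt n+\rho)$. Thus $E[1_{\Omega_c}|Y|^4]\le(Cn)^{2t}$. By Chebyshev's inequality, at cost $n^{O(t)}$ we obtain matrices with $\|\hat H_c-H_c\|_F\le2^{-t}$ for all $c$. Put $\hat P_c(v)=\hat H_c[(1,v)^{\otimes t}]+1$. By (R2),
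$$P_c\le_{2t}\hat P_c\le_{2t}P_c+2 .$$

Let $\mathcal F$ consist of the polynomials
$$f_{c,m}(v)=a_m\big(1+e^{3\lambda r-m}\hat P_c(v)\big),\qquad a_m=22m/\lambda^2,$$
for $c\in L$ and even $m$ with $2\le m\le\lambda^2$. Since $22>8e$, Claim 1 gives
$$(\Sigma[v]/a_m)^m\le_{4t}e^{3\lambda r-m}\hat P_c(v).$$
Substituting $y=\Sigma[v]/a_m$ in $y\le1+y^m$ proves (i).

For (ii), take $c$ from Claim 2, so that $\hat P_c(v)\le e^{2\lambda r+\lambda^2\sigma^2/2}$. Let $m$ be the least even integer that is at least $5\lambda r+\lambda^2\sigma^2/2$. As $\sigma\le1$, we have $m\le6\lambda r+\lambda^2\sigma^2/2\le\lambda^2$. Therefore
$$f_{c,m}(v)\le2a_m\le264r/\lambda+22\sigma^2\le\eta+22\kappa\Sigma[v].\qquad\square$$

REMARK. The extreme center depends on $v$, and we give no sum of squares proof of (ii). The algorithm below uses (ii) only pointwise.

### 3.5. Improving an envelope

Let $K=5\cdot10^5\kappa^5$ and $\eta=1/(2K)$.

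THE ALGORITHM.

1. Compute $L$, the family $\mathcal F$ of Lemma 8, and a symmetric matrix $\hat M$ with $\|\hat M-M\|_F\le\eta$.

2. Find positive semidefinite matrices $S,T$ such that
$$S[v]\le_{4t}f(v)\ \text{ for all }f\in\mathcal F,\qquad\hat M\preceq2\kappa S+T+\eta I,\qquad\operatorname{tr}T\le74r^2.$$

3. Put $W=S+\eta I$. Take a basis of $\Re^n$ that is orthonormal for the form $W$ and orthogonal for the form $T$. Let $U$ be the span of the basis vectors $u$ with $T[u]>1$, and let $V$ be the span of the others. (The subspace $U$ holds the directions in which $W$ may be too small.)

4. Take a net of mesh $\eta/(400\kappa)$ in the Euclidean unit sphere of $U$. Find a quadratic form $Q$ on $U$ such that $0\preceq Q\preceq2I$ and, at every point $u$ of the net,
$$Q[u]\le f_*(u)+\eta\le22\kappa Q[u].$$

5. Output the matrix $A'$ defined by $A'[u+v]=60\kappa^2Q[u]+12\kappa^2W[v]$ for $u\in U$ and $v\in V$.

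LEMMA 9. *Given an envelope $A$, one can find at cost $n^{O(\kappa^{10}\ell)}$ an envelope $A'$ with $A'\preceq K\Sigma+A/2$.*

PROOF. Apply $A^{-1/2}$ to the data, so that $A=I$, and run the algorithm. Put $G=\Sigma+\eta I$.

By Lemmas 7 and 8(i), step 2 has the solution $S=\Sigma$, $T=2E[\nu\nu^T]$. For any solution, Lemma 8(ii) gives $S\preceq22\kappa\Sigma+\eta I$, and Lemma 7 gives $\frac45\Sigma\preceq2\kappa S+T+2\eta I$. Hence
$$W\preceq22\kappa G,\qquad G\preceq4\kappa W+2T. \tag{7}$$
In particular,
$$G[v]\le6\kappa W[v]\qquad\text{for }v\in V. \tag{8}$$
Also $\dim U\le\operatorname{tr}(W^{-1}T)\le74r^2/\eta$. So the net can be taken to have $\exp(O(\kappa^5\log(2\kappa)\,\ell))$ points. Since $t=O(\kappa^{10}\ell)$, the total cost is as stated.

By Lemma 8, $G[u]\le f_*(u)+\eta\le22\kappa G[u]$ for unit $u$. So the restriction of $G$ to $U$ solves step 4, and every solution satisfies $G/(22\kappa)\le Q\le22\kappa G$ on the net. Moving a unit vector $u\in U$ to the net changes $Q[u]$ and $G[u]$ by at most $\eta/(100\kappa)\le G[u]/(100\kappa)$. Therefore
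$$G[u]/(30\kappa)\le Q[u]\le30\kappa G[u]\qquad\text{for }u\in U. \tag{9}$$

Let $y=u+v$ with $u\in U$ and $v\in V$. By (8) and (9),
$$A'[y]\ge2\kappa(G[u]+G[v])\ge\kappa G[y]\ge\Sigma_i[y],$$
so $A'$ is an envelope. For the upper bound, $U$ and $V$ are orthogonal for $W$, so (7) gives $W[v]\le W[y]\le22\kappa G[y]$. Then (8) gives $G[v]\le132\kappa^2G[y]$, and hence
$$G[u]\le2G[y]+2G[v]\le266\kappa^2G[y].$$
By (9),
$$A'[y]\le(60\cdot30\cdot266\,\kappa^5+264\kappa^3)\,G[y]\le KG[y]=K\Sigma[y]+|y|^2/2.\qquad\square$$

### 3.6. The complete algorithm

Iterating Lemma 9 leads to a good envelope, but the number of rounds depends on the first one. We remove this dependence by restarting from pairs of nearby samples.

PROOF OF THEOREM 3. Put $\Phi=\lceil w^{-2}\rceil$ and
$$\delta'=\frac\delta{2\Phi},\qquad N=\Big\lceil\frac{32n^2}{w^3\delta'}\Big\rceil,\qquad\tau=\frac{4Nn}{\delta'},\qquad J=\lceil\log_2(128N\tau)\rceil.$$
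Perform $\Phi$ phases. A phase starts with an envelope $A$, except that in the first phase we interpret $|\cdot|_A$ as zero.

1. Draw $N$ pairs $(x,x')$ of samples. Let $B$ be the sum of $(x-x')(x-x')^T$ over the pairs with $|x-x'|_A^2\le4\tau$.

2. Starting from $B$, apply Lemma 9 $J$ times, each time with failure probability $\delta'/J$. The result $A^+$ starts the next phase.

Consider one phase. By Markov's inequality, with probability at least $1-\delta'/2$, each of the $2N$ samples $p_i+z$ has $|z|^2_{\Sigma_i}\le\tau$. Then every pair drawn from a single component is included in $B$. In coordinates where $\Sigma_i=I$, the sum over all pairs from component $i$ has mean $2Nw_i^2I$ and mean square Frobenius deviation at most $16n^2Nw_i^2$. So with probability at least $1-\delta'/2$ this sum dominates $\Sigma_i$, for every $i$. Thus $B$ is an envelope. Assume these events, and the success of Lemma 9, in all phases. The total failure probability is at most $\delta$.

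Define
$$b(A)=\max\{|p_i-p_j|_\Sigma^2:\ |p_i-p_j|_A^2\le16\tau\},$$
where $i=j$ is allowed. An included pair from components $i,j$ has $|p_i-p_j|_A^2\le16\tau$, and therefore $|x-x'|_\Sigma^2\le2b(A)+8\kappa\tau$. Hence $B\preceq N(2b(A)+8\kappa\tau)\Sigma$, and
$$A^+\preceq2K\Sigma+2^{-J}B\preceq\Big(3K+\frac{b(A)}{64\tau}\Big)\Sigma. \tag{10}$$
It follows that $b(A^+)\le48\tau K+b(A)/4$. So $b$ strictly decreases while it exceeds $64\tau K$, and once it is at most $64\tau K$ it stays so. There are fewer than $k^2\le\Phi$ possible nonzero values of $b$. Thus $b\le64\tau K$ at the start of the last phase, and by (10) the final envelope is at most $4K\Sigma$. □

## 4. Algorithm for classification

Apply Theorem 3, change coordinates so that $A=I$, and put $K_1=4K$. For the rest of the paper,
$$K_1^{-1}I\preceq\Sigma\preceq\Sigma_i\preceq I. \tag{11}$$
Compute $L$ and $h$ in these coordinates. The point $h(x)$ estimates the center of the component that produced $x$. To handle concentric components we also estimate its covariance, from the matrix
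$$y(x)=(x-h(x))(x-h(x))^T.$$
In the next lemma the variable $B$ ranges over the Euclidean space of symmetric matrices, of dimension $d=n(n+1)/2$. Sum of squares bounds for the moments of Gaussian quadratic forms are known (see [3]). We must also allow for the dependence of $h(x)$ on $x$.

LEMMA 10. *For all $i$ and all integers $j\ge\ell$, we have $E_i\langle y(x)-\Sigma_i,B\rangle^{2j}\le_{4j}(C_1j)^{2j}$.*

PROOF. Fix $c\in L$. Put $a=p_i-c$, $z=x-p_i$ and $B'=\Sigma_i^{1/2}B\Sigma_i^{1/2}$. On the event $h(x)=c$, the inner product equals
$$Z_c=(B[z]-\operatorname{tr}B')+2z^TBa+B[a].$$
By Wick's formula, the $2j$th moment of the first summand is a sum of at most $(4j-1)!!\le(2j)^{2j}$ terms. Each term is a product $\Pi$ of traces $\operatorname{tr}B'^{\,l}$, with exponents $l\ge2$ that add up to $2j$. Cauchy–Schwarz and (R2) give
$$(\operatorname{tr}B'^{\,l})^2\le_{2l}\|B'\|_F^{2l}\le_{2l}1,$$
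so $\Pi\le_{4j}(1+\Pi^2)/2\le_{4j}1$. By (R2), the $2j$th moments of the other two summands are bounded in the same sense by $(4j|a|^2)^j$ and $|a|^{4j}$. Thus (R3) gives $E_iZ_c^{2j}\le_{4j}(C(j+|a|^2))^{2j}$. By Lemma 4,
$$E_i[1_{h(x)=c}Z_c^{2j}]\le_{4j}9^j\,{\Pr}_i(h(x)=c)^{1/2}\,(C(j+|a|^2))^{2j}.$$
If $|a|<6r$, then $|a|^2=O(j)$. Otherwise the probability is at most $e^{-|a|^2/200}$, by (6). In both cases the right side is at most $(Cj)^{2j}$. Sum over the at most $e^\ell\le e^j$ choices of $c$. □

Apply Lemma 5 to $y(x)$, with $q_i=\Sigma_i$ and $s=C_1\ell$. Its first hypothesis is Lemma 10 with $j=\ell$. Its second follows from the case $j=2\ell$, applied to each of the $d$ coordinates. We obtain a set $L'$ of at most $4/w$ matrices that is $160C_1\ell$-close to $\{\Sigma_1,\dots,\Sigma_k\}$ in Frobenius norm. Let $h'$ be the nearest point map of $L'$.

PROOF OF THEOREM 1. Put $\theta_i=(p_i,\Sigma_i)$ and $\theta(x)=(h(x),h'(y(x)))$. On such pairs use the metric
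$$\operatorname{dist}((p,S),(p',S'))=(|p-p'|^2+\|S-S'\|_F)^{1/2}.$$
By Lemma 10 and Markov's inequality, $\Pr_i(\langle y(x)-\Sigma_i,B\rangle\ge eC_1j)\le e^{-2j}$ whenever $\|B\|_F\le1$ and $j\ge\ell$. The deterministic inequality (5) applies equally to $L'$, with $160C_1\ell$ in place of $r$. Hence
$${\Pr}_i\big(\|h'(y(x))-\Sigma_i\|_F>480C_1\ell+2eC_1j\big)\le e^{-j}\qquad\text{for }j\ge\ell.$$
Together with (6), this gives a constant $C_2\ge1$ such that
$${\Pr}_i(\operatorname{dist}(\theta(x),\theta_i)\ge D)\le e^{-D^2/C_2}\qquad\text{for }D\ge r_1:=C_2\sqrt\ell. \tag{12}$$
At $D=r_1$ the bound is at most $w/8$. So we may draw $\mathrm{poly}(1/w,1/\delta)$ samples and apply the selection step of Lemma 5 to the points $\theta(x)$, with $r_0=r_1$. It returns at most $4/w$ representatives that are $5r_1$-close to $\{\theta_1,\dots,\theta_k\}$.

By (1) and (11), the $\theta_i$ have pairwise distances at least $D_0=\Delta/\sqrt{K_1}$. The hypothesis on $\Delta$ ensures $D_0\ge30r_1$. Two representatives are therefore near the same $\theta_i$ exactly when their distance is at most $10r_1$. This divides them into $k$ groups.

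Label $x$ by the group of the representative nearest to $\theta(x)$. The label is $i$ whenever $\operatorname{dist}(\theta(x),\theta_i)<D_0/3$. By (12), this fails for a sample from $F_i$ with probability at most $\exp(-\Delta^2/(9C_2K_1))$. □

## 5. Max-likelihood density estimation

We keep (11) and drop the separation condition. We shall maximize the likelihood over a convex family of densities that nearly contains $F$. Its members are mixtures of Gaussians multiplied by squared polynomials, a form used by Gallant and Nychka [16]. First we choose the Gaussians.

LEMMA 11. *At cost $n^{O(\ell)}$ one can list at most $16/w^2$ Gaussians $N(c,R)$, with $K_1^{-1}I\preceq R\preceq I$, such that for each $i$ one of them satisfies*
$$|p_i-c|^2+\|\Sigma_i-R\|_F^2=O(\ell^2).$$
*If $\kappa=1$, the bound is $O(\ell)$.*

PROOF. The set $\{R:K_1^{-1}I\preceq R\preceq I\}$ is convex and contains every $\Sigma_i$. In general, let $c$ range over $L$, and let $R$ range over the Frobenius projections of the members of $L'$ onto this set. Projection does not increase the distance to $\Sigma_i$.

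If $\kappa=1$, let $R$ instead be the projection of an estimate $\hat M$ with $\|\hat M-M\|_F\le1$. Put $X=R-\Sigma$. In the notation of Lemma 7, $M-\Sigma=E[z\nu^T+\nu z^T+\nu\nu^T]$. We have $X\preceq I$ and $E|Xz|^2\le\|X\|_F^2$. The characterization of the projection gives
$$\|X\|_F^2\le\langle\hat M-\Sigma,X\rangle\le\|X\|_F+2\|X\|_F(E|\nu|^2)^{1/2}+E|\nu|^2 .$$
Since $E|\nu|^2=O(\ell)$, we get $\|X\|_F^2=O(\ell)$. □

LEMMA 12. *Let $\gamma$ be the density of $N(0,I)$ and $F_0$ that of $N(\mu,\Gamma)$, where $K_1^{-1}I\preceq\Gamma\preceq K_1I$. Suppose that*
$$m\ge9K_1^2(|\mu|^2+\|\Gamma-I\|_F^2)+3K_1\log(9/\varepsilon^4).$$
*Then some polynomial $q$ of degree at most $m$ satisfies $\int q^2\gamma=1$ and $\int|q^2\gamma-F_0|\le\varepsilon^2$.*

PROOF. The function $\psi=\sqrt{F_0/\gamma}$ is a unit vector in $L^2(\gamma)$. Let $\psi_j$ be its Hermite component of degree $j$. Completing the square shows that $\psi\gamma$ is a constant $\beta\le1$ times the density of $N(\mu',I+X)$, where
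$$\mu'=(I+\Gamma)^{-1}\mu,\qquad X=(\Gamma-I)(\Gamma+I)^{-1}.$$
Use coordinates in which $X$ is diagonal, with entries $x_l$. Put $\alpha=1+1/(2K_1)$. Since $|x_l|\le1-1/K_1$, we have $\alpha|x_l|\le1-1/(2K_1)$.

The Ornstein–Uhlenbeck operator with correlation $\alpha^{-1/2}$ maps $N(\sqrt\alpha\mu',I+\alpha X)$ to $N(\mu',I+X)$. On densities relative to $\gamma$, it multiplies the Hermite component of degree $j$ by $\alpha^{-j/2}$. Computing the squared norm of the first of these relative densities, we obtain
$$\sum_j\alpha^j\|\psi_j\|^2=\beta^2\prod_l\frac{\exp\big(\alpha\mu_l'^2/(1-\alpha x_l)\big)}{\sqrt{1-\alpha^2x_l^2}}\le\exp\big(3K_1(|\mu|^2+\|\Gamma-I\|_F^2)\big).$$
As $\log\alpha\ge1/(3K_1)$, this gives $\sum_{j>m}\|\psi_j\|^2\le\varepsilon^4/9$. Let $q$ be $\sum_{j\le m}\psi_j$, scaled to unit norm. Then $\|q-\psi\|^2\le2\varepsilon^4/9$, and $\int|q^2-\psi^2|\gamma\le2\|q-\psi\|\le\varepsilon^2$. □

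PROOF OF THEOREM 2. For each density $g$ listed in Lemma 11, let $e_g(x)$ be the vector of Hermite polynomials of degree at most $m$ that are orthonormal in $L^2(g)$. Let $\mathcal G$ be the convex family of densities
$$G(x)=\sum_gg(x)\,Q_g[e_g(x)],\qquad Q_g\succeq0,\quad\sum_g\operatorname{tr}Q_g=1.$$
Take $m=O(K_1^4\ell^2+K_1\log(1/\varepsilon))$, or $m=O(\ell+\log(1/\varepsilon))$ if $\kappa=1$. Apply Lemma 12 to each $F_i$, in coordinates that make its listed Gaussian standard. Mixing the results gives $G^*\in\mathcal G$ with $\int|F-G^*|\le\varepsilon^2$. Note that $G^*>0$ almost everywhere.

The family $\mathcal G$ lies in a linear space of dimension $D=n^{O(m)}$. Draw $N=\mathrm{poly}(D,1/\varepsilon,1/\delta)$ samples, and let $\hat E$ denote their average. The log-likelihood $\hat E\log G$ is concave in the matrices $Q_g$. So in polynomial time we can find $\hat G\in\mathcal G$ that maximizes it to within $\varepsilon^2$.

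We analyze $\hat G$ by the midpoint argument for convex models (see [23, 4]). Put $\phi=(G^*-\hat G)/(G^*+\hat G)\in[-1,1]$. Since $1-1/y\le\log y$ and $(G^*+\hat G)/2\in\mathcal G$,
$$\hat E\phi\le\hat E\log\frac{G^*+\hat G}{2\hat G}\le\varepsilon^2 .$$
Each set $\{\phi>a\}$ is the set where $(1-a)G^*-(1+a)\hat G$ is positive. The positivity sets of a $D$-dimensional space of functions have VC dimension at most $D$. By the Vapnik–Chervonenkis theorem [24], with probability $1-\delta$ all their empirical frequencies are within $\varepsilon^2/2$ of their probabilities. Integrating over $a\in[-1,1]$ gives $\int F\phi\le2\varepsilon^2$, and so $\int G^*\phi\le3\varepsilon^2$. On the other hand,
$$\int G^*\phi=\frac12\int\frac{(G^*-\hat G)^2}{G^*+\hat G}\ge\frac14\Big(\int|G^*-\hat G|\Big)^2 .$$
Hence $\int|F-\hat G|\le5\varepsilon$. Replace $\varepsilon$ by $\varepsilon/3$ and undo the change of coordinates. □

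## 6. Conclusions

For a common covariance, a lower bound $w$ on the weights is enough to classify a separated mixture, or to estimate the density of any mixture to constant accuracy, at cost $n^{O(\log(1/w))}$. Three questions remain.

The first concerns components of very different sizes. Our bounds are quasi-polynomial when $\kappa$ is polylogarithmic, and we have not optimized the powers of $\kappa$. Can one handle covariances $s_i^2\Sigma$ with $\Sigma$ unknown and arbitrary scales $s_i$? The component that is extreme in a given direction may then be much smaller than the others.

The second concerns the density estimate, which is not itself a mixture of $k$ Gaussians. We do not know how few Gaussian components an estimate found at the same cost can have.

The third concerns outliers. Lemma 8 reads information from tails of probability $w^{O(1)}$ when $\kappa$ is constant. As noted in [7], a small fraction of outliers can imitate the light components of the hard examples. It would be interesting to determine how much contamination is compatible with quasi-polynomial time.

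## REFERENCES

[1] ANDERSON, P., BAFNA, M., BUHAI, R.-D., KOTHARI, P. K. and STEURER, D. (2024). Dimension reduction via sum-of-squares and improved clustering algorithms for non-spherical mixtures. arXiv:2411.12438.

[2] ARORA, S. and KANNAN, R. (2005). Learning mixtures of separated nonspherical Gaussians. *Ann. Appl. Probab.* **15** 69–92.

[3] BAKSHI, A., DIAKONIKOLAS, I., HOPKINS, S. B., KANE, D. M., KARMALKAR, S. and KOTHARI, P. K. (2020). Outlier-robust clustering of Gaussians and other non-spherical mixtures. In *Proc. 61st FOCS*.

[4] BARAUD, Y. and BIRGÉ, L. (2018). Rho-estimators revisited: General theory and applications. *Ann. Statist.* **46** 3767–3804.

[5] BRUBAKER, S. C. and VEMPALA, S. (2008). Isotropic PCA and affine-invariant clustering. In *Proc. 49th FOCS*.

[6] BRUNA, J., REGEV, O., SONG, M. J. and TANG, Y. (2021). Continuous LWE. In *Proc. 53rd STOC*.

[7] BUHAI, R.-D. and STEURER, D. (2023). Beyond parallel pancakes: Quasi-polynomial time guarantees for non-spherical Gaussian mixtures. In *Proc. 36th COLT*. arXiv:2112.05445.

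[8] CHEN, S., KONTONIS, V. and SHAH, K. (2025). Learning general Gaussian mixtures with efficient score matching. In *Proc. 38th COLT*.

[9] DASGUPTA, S. (1999). Learning mixtures of Gaussians. In *Proc. 40th FOCS* 634–644.

[10] DIAKONIKOLAS, I. and KANE, D. M. (2024). Implicit high-order moment tensor estimation and learning latent variable models. arXiv:2411.15669.

[11] DIAKONIKOLAS, I., KANE, D. M., KARMALKAR, S., LEE, J. C. H. and PITTAS, T. (2025). On learning parallel pancakes with mostly uniform weights. In *Proc. 42nd ICML*. arXiv:2504.15251.

[12] DIAKONIKOLAS, I., KANE, D. M., KARMALKAR, S., PENSIA, A. and PITTAS, T. (2022). List-decodable sparse mean estimation via difference-of-pairs filtering. In *Advances in Neural Information Processing Systems* **35**.

[13] DIAKONIKOLAS, I., KANE, D. M. and STEWART, A. (2017). Statistical query lower bounds for robust estimation of high-dimensional Gaussians and Gaussian mixtures. In *Proc. 58th FOCS*.

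[14] DIAKONIKOLAS, I., KANE, D. M. and STEWART, A. (2018). List-decodable robust mean estimation and learning mixtures of spherical Gaussians. In *Proc. 50th STOC*.

[15] DO, T. N. and DAO, H. Q. (2026). Optimal recovery from moments and polynomial-time density estimation for Gaussian location mixtures. arXiv:2611.36890.

[16] GALLANT, A. R. and NYCHKA, D. W. (1987). Semi-nonparametric maximum likelihood estimation. *Econometrica* **55** 363–390.

[17] GATMIRY, K., KELNER, J. and LEE, H. (2025). Learning mixtures of Gaussians using diffusion models. In *Proc. 38th COLT*.

[18] HOPKINS, S. B. and LI, J. (2018). Mixture models, robustness, and sum of squares proofs. In *Proc. 50th STOC*.

[19] KOTHARI, P. K., STEINHARDT, J. and STEURER, D. (2018). Robust moment estimation and improved clustering via sum of squares. In *Proc. 50th STOC*.

[20] LIU, A. and LI, J. (2022). Clustering mixtures with almost optimal separation in polynomial time. In *Proc. 54th STOC* 1248–1261.

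[21] MOITRA, A. and VALIANT, G. (2010). Settling the polynomial learnability of mixtures of Gaussians. In *Proc. 51st FOCS* 93–102.

[22] O'DONNELL, R. (2014). *Analysis of Boolean Functions.* Cambridge Univ. Press.

[23] VAN DE GEER, S. (2000). *Empirical Processes in M-Estimation.* Cambridge Univ. Press.

[24] VAPNIK, V. N. and CHERVONENKIS, A. YA. (1971). On the uniform convergence of relative frequencies of events to their probabilities. *Theory Probab. Appl.* **16** 264–280.

[25] VEMPALA, S. and WANG, G. (2004). A spectral algorithm for learning mixture models. *J. Comput. System Sci.* **68** 841–860.
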